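\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\numberwithin{equation}{section}

\def\R{\mathbb{R}}
\def\Z{\mathbb{Z}}
\def\eps{\epsilon}
\def\ekin{E_{\rm kin}}
\def\epot{E_{\rm pot}}
\def\fin{f^{\rm in}}
\def\dist{\mathop{\rm dist}}
\def\cH{{\cal H}}
\def\K{{\cal K}}
\def\W{{\cal W}}
\def\prf{\noindent{\bf Proof.} }
\def\prfe{\hspace*{\fill}$\Box$\par\smallskip}

\title{The lifetime of stable galaxies\\ in the softened $N$-body problem}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We consider $N$ stars which interact through a softened Newtonian potential and are sampled from a spherical galaxy whose distribution function decreases with the particle energy. We prove that they stay close to this galaxy for a time which is a power of $N$; mean-field estimates give only $\log N$. For the Hamiltonian dynamics we reach $N^{1/11}$, up to logarithms. If escaping stars are deleted and the coordinates suffer random errors whose size is an arbitrarily high power of $1/N$, we reach $N/(\log N)^5$. Up to logarithms this is the expected relaxation time. The proof uses the energy-Casimir method. The Casimir inequalities for the finite system are obtained by counting the force fields which it can generate.
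\end{abstract}

\section{Introduction}

In stellar dynamics a galaxy or a star cluster is modeled by $N$ stars of mass $1/N$ whose positions and velocities $Z_i=(X_i,V_i)\in\R^6$ obey
\begin{equation}\label{nbody}
\dot X_i=V_i,\qquad \dot V_i=-\frac1N\sum_j\nabla W(X_i-X_j),\qquad
W(x)=-\frac1{\sqrt{|x|^2+\eps^2}}.
\end{equation}
The length $\eps>0$ is Plummer's softening, commonly used in simulations to suppress very close encounters. A star crosses the system in a time of order one. For large $N$ and small $\eps$ one replaces the stars by a density $f$ on phase space, and (\ref{nbody}) by the Vlasov-Poisson system
\begin{equation}\label{vp}
\partial_tf+v\cdot\nabla_xf-\nabla U_f\cdot\nabla_vf=0,\qquad
U_f=-\frac1{|x|}*\rho_f,\qquad \rho_f=\int f\,dv .
\end{equation}
The latter has steady states of the form
\begin{equation}\label{steady}
f_0(x,v)=\phi(E),\qquad E=\frac12|v|^2+U_{f_0}(x),
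\end{equation}
such as the polytropes and the King models. They are nonlinearly stable if $\phi$ is decreasing \cite{LMR}.

We ask for how long the finite system inherits this stability. By Chandrasekhar's heuristic estimate \cite{Ch,BT}, encounters between stars change their distribution only after the relaxation time, which is of order $N$ up to a logarithm. The use of (\ref{vp}) in astrophysics rests on this estimate. The classical rigorous results \cite{BH,D} compare (\ref{nbody}) with a solution of the Vlasov equation by Gronwall's lemma, and they end at times of order $\log N$.

Let the stars be sampled independently from $f_0$ and let $\eps$ be small. We prove that with probability at least $1-3/N$ their distribution stays close to a translate of $f_0$ as long as
\[
t^{11}(\log N)^5\le\eps^{36}N .
\]
The softening may be fixed or may shrink like a small power of $1/N$. We also treat two features of cluster simulations. One is round-off, modeled by independent errors of size $\sigma=N^{-p}$ in all coordinates once per unit time, where $p\ge3$ is arbitrary. The other is the deletion of escapers, i.e., of stars whose energy has risen above a fixed negative level, which may be as close to zero as we like. With either feature the exponent $11$ drops to $6$. With both it drops to $1$, and the galaxy survives up to the time
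\[
t=\frac{\eps^{36}N}{(p\log N)^5}.
\]
The precise statement is Theorem~\ref{main}.

The approach goes back to Guo and Rein \cite{GR}, see also \cite{G,R}. They obtain a steady state as a minimizer of an energy-Casimir functional, show by scaling and splitting that a minimizing sequence cannot lose mass, and deduce stability. The Vlasov equation enters their argument only through its conservation laws, so the length of the time interval plays no role. The system (\ref{nbody}) conserves energy, but it has no Casimir functionals: $\int Q(f)$ makes no sense for point masses, and relaxation eventually violates the constraints which these functionals impose.

We recover these constraints as follows. If the force field were prescribed, the stars would be independent, and their distribution would be close to $f_0$ transported by a volume preserving flow. The actual field depends on the stars. But it is analytic, so its whole history can be written down, very accurately, with far fewer than $N$ digits. The law of large numbers fails with a probability which is exponentially small in $N$, and hence it holds for all these histories at once. No assumption on the regularity of the orbits is needed.

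Section 2 defines the model and contains some deterministic bounds. In Section 3 we count the force fields and prove the Casimir inequalities, for arbitrary bounded and compactly supported initial densities. In Section 4 we show that a density which satisfies these inequalities and has almost minimal energy is close to $f_0$, even if it may have lost mass. The last section combines the two results.

We add some references. Closest to this paper is the work of Caglioti and Rousset \cite{CR1,CR2}. For smooth interactions they justified the particle approximation of certain stable stationary states, such as spatially homogeneous ones, up to a small power of $N$. Duerinckx and Saint-Raymond \cite{DS} identified the Lenard-Balescu correction near a homogeneous thermal equilibrium, also on times which are a small power of $N$. Near unstable equilibria the mean-field approximation does break down at times of order $\log N$ \cite{HN}. On fixed time intervals much smaller cut-offs than ours can be treated \cite{HJ,LP}. We know of no earlier result beyond logarithmic times for self-gravitating galaxies, and of none which approaches the relaxation time away from thermal equilibrium. Our count of analytic functions is that of Kolmogorov and Tikhomirov \cite{KT}. A union bound over short descriptions is a standard device in learning theory \cite{BEHW}, and low complexity is used in a related way for static mean-field problems in \cite{CD}. The variational characterization of general states (\ref{steady}) is due to Lemou, M\'ehats, and Rapha\"el \cite{LMR}.

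\section{Preliminaries; a priori bounds}

Let $\fin$ be a bounded probability density on $\R^6$ with compact support, and let $Z_1(0),\dots,Z_N(0)$ be independent with this density. We fix $0<\eps\le1$, $\sigma\ge0$, and $E_*<0$. The set of stars present at time $t$ is $A_t$, with $A_0=\{1,\dots,N\}$, and
\[
\mu_{t,A}:=\frac1N\sum_{i\in A}\delta_{Z_i(t)},\qquad \mu_t:=\mu_{t,A_t}.
\]
On each interval $[n,n+1[$, $n=0,1,\dots$, we have $A_t=A_n$, and the stars in $A_n$ solve (\ref{nbody}) with the sum restricted to $A_n$. At time $n+1$ two steps are carried out.
\begin{itemize}
\item[(R)] For $i\in A_n$ we set $Z_i(n+1):=Z_i(n+1-)+\sigma\xi_i(n+1)$. The $\xi_i(n)$ are uniformly distributed on $[-1,1]^6$, independent of each other and of the initial data.
\item[(D)] In the model {\em with deletion}, $A_{n+1}$ consists of those $i\in A_n$ whose energy
\[
E_i:=\frac12|V_i|^2+\frac1N\sum_{j\in A_n}W(X_i-X_j)
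\]
is less than $E_*$ after step (R). In the model {\em without deletion}, $A_{n+1}:=A_n$.
\end{itemize}
For $\sigma=0$ and without deletion this is exactly the Hamiltonian system (\ref{nbody}).

Let $T\ge1$ be an integer. By a {\em state} we mean one of the measures $\mu_t$ with $0\le t\le T$, or one of the measures $\mu_{n,A}$ with $1\le n\le T$ and $A_n\subset A\subset A_{n-1}$. We put
\[
\Theta_1:=\begin{cases}1&\text{with deletion},\\ T&\text{without},\end{cases}
\qquad
(\Theta_2,\Lambda):=\begin{cases}(1,\ \log(1/\sigma))&\text{if }\sigma>0,\\ (T,\ \log N)&\text{if }\sigma=0,\end{cases}
\]
and let $\kappa\in\{1,6,11\}$ be the exponent for which $T^\kappa=T\,\Theta_1^5\,\Theta_2^5$. Constants $C$ and $c$ depend only on $\fin$ and $E_*$. In this section and the next we make the following

\smallskip\noindent
{\bf Assumptions on the parameters:} $N\ge3$, $0\le\sigma\le N^{-3}$, and
\begin{equation}\label{param}
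T^\kappa\Lambda^5\le h^{36}N
\end{equation}
for some $0<h\le\min\{\eps,h_0\}$. Here $h_0>0$ is a sufficiently small constant.

\smallskip
In particular $\Lambda\ge\log N\ge1$, $N\ge h^{-36}$, and $T\le h^{36}N$.

For a finite measure $\mu$ on $\R^6$ with mass $|\mu|$ we define
\[
\ekin(\mu):=\frac12\int|v|^2d\mu,\qquad
\cH_\eps(\mu):=\ekin(\mu)+\frac12\int\!\!\int W(x-x')\,d\mu\,d\mu .
\]
Densities are identified with measures. For a density $g$ the Newtonian energy is
\[
\cH(g):=\ekin(g)+\epot(g),\qquad
\epot(g):=\frac12\int U_g\rho_g=-\frac1{8\pi}\|\nabla U_g\|_2^2 .
\]
Clearly $\cH(g)\le\cH_\eps(g)$. We measure distances by
\[
d(\mu,\nu):=\sup\Bigl\{\int\psi\,d(\mu-\nu)\ \Big|\ |\psi|\le1,\ {\rm Lip}\,\psi\le1\Bigr\}.
\]
The Casimir constraints are collected in the set
\[
\K(\fin):=\Bigl\{g\ge0\ \Big|\ \int(g-\lambda)_+\le\int(\fin-\lambda)_+\ \text{ for all }\lambda\ge0\Bigr\}.
\]
Its elements satisfy $\int g\le1$ and $\|g\|_\infty\le\|\fin\|_\infty$. The set is preserved by volume preserving maps and by making $g\ge0$ smaller. By Jensen's inequality it is also preserved by convolution with a probability measure and by averaging over the cells of a partition. It is weak-$*$ closed in $L^\infty$. The usual interpolation estimates, cf.\ \cite{R}, give
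\begin{equation}\label{interp}
\|\rho_g\|_{5/3}^{5/3}\le C\ekin(g),\qquad|\epot(g)|\le C\ekin(g)^{1/2},\qquad g\in\K(\fin).
\end{equation}

The following bounds hold for all values of the random variables.

\begin{lemma}\label{apriori}
\begin{itemize}
\item[{\rm(a)}] Every state $\mu$ satisfies $\ekin(\mu)\le C/\eps$ and
\[
\cH_\eps(\mu)\le\cH_\eps(\mu_0)+|E_*|(1-|\mu|)+C/N .
\]
\item[{\rm(b)}] Let $P:=C_1\Theta_1^{1/2}\eps^{-2}$ with a large constant $C_1\ge1$. For each $n<T$ there is a collection of at most $C\Theta_1^{9/2}\eps^{-7}$ unit cubes of the lattice $\Z^3$, contained in $\{|x|\le2N^2\}$, with the following property. If $i\in A_n$ and $n\le t\le n+1$, then $X_i(t)$ lies in one of these cubes and $|V_i(t)|\le P$.
\end{itemize}
\end{lemma}

\prf
Since $|\nabla W|\le\eps^{-2}$, all speeds are at most $CT\eps^{-2}\le N$, and all positions lie in $\{|x|\le N^2\}$. Hence one step (R) changes $\cH_\eps$, and each $E_i$, by at most $C\sigma N\le CN^{-2}$. Between integer times $\cH_\eps$ is conserved. Deleting a set $S$ of stars with $E_i\ge E_*$ changes $\cH_\eps$ by
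\[
-\frac1N\sum_{i\in S}E_i+\frac1{2N^2}\sum_{i,j\in S}W(X_i-X_j)\le|E_*|\,\frac{\#S}N .
\]
This proves the second inequality in (a). The first follows from it, because $\cH_\eps(\mu_0)\le C$ and $W\ge-1/\eps$.

We turn to (b). Without deletion we have, between integer times,
\[
|\dot E_i|=\Bigl|\frac1N\sum_j\nabla W(X_i-X_j)\cdot V_j\Bigr|\le\eps^{-2}\bigl(2\ekin(\mu_t)\bigr)^{1/2}\le C\eps^{-5/2}.
\]
Thus $|V_i|^2\le CT\eps^{-5/2}$. All stars therefore stay in a ball of radius $CT^{3/2}\eps^{-2}$, and (b) follows.

With deletion, let $n\ge1$ and $i\in A_n$. Then $|V_i(n)|^2\le2/\eps$, so the speed is at most $C\eps^{-2}$ up to time $n+1$. Moreover the potential of $\mu_{n,A_{n-1}}$ at $X_i(n)$ is below $E_*$. Mass at distance more than $r:=2/|E_*|$ contributes at most $|E_*|/2$ to the modulus of this potential. So the ball of radius $r$ about $X_i(n)$ carries mass at least $\eps|E_*|/2$. At most $C/\eps$ such balls can be disjoint, and hence the points $X_i(n)$, $i\in A_n$, are covered by $C/\eps$ balls of radius $2r$. Up to time $n+1$ they move by at most $C\eps^{-2}$, which gives $C\eps^{-7}$ cubes. For $n=0$ we use the compact support of $\fin$ instead.
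\prfe

\section{Coding and counting}

The force field of the stars is
\[
F_t(x):=-\frac1N\sum_{j\in A_t}\nabla W(x-X_j(t)).
\]
It is Lipschitz in $x$ with constant $C\eps^{-3}$. We first show that it can be chosen, up to a tiny error, from a list which is fixed in advance and is not too long.

\begin{lemma}\label{code}
Let $L\ge\log N$ be an integer. There is a finite, non-random set $\W$ of vector fields $\Phi:[0,1[\,\times\R^3\to\R^3$, piecewise polynomial in the first variable and smooth with compact support in the second, such that
\[
\log\#\W\le C\,\Theta_1^5\,\eps^{-13}L^5
\]
and the following holds. For all values of the random variables and every $n<T$ some $\Phi\in\W$ satisfies
\begin{equation}\label{approx}
|\Phi(s,x)-F_{n+s}(x)|\le e^{-L}
\end{equation}
whenever $0\le s<1$ and $|x-X_i(n+s)|\le1$ for some $i\in A_n$.
\end{lemma}

\prf
For $x\in\mathbb{C}^3$ with $|{\rm Im}\,x|<\eps/2$ the real part of $x\cdot x+\eps^2$ is at least $|{\rm Re}\,x|^2+3\eps^2/4$. Hence $\nabla W$ extends holomorphically to this strip, with $|\nabla W|\le2\eps^{-2}$.

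Fix $t_0\in[n,n+1[$ and put $s_0:=c\,\eps/P$. Consider the integral form of (\ref{nbody}),
\begin{align*}
X_i(t_0+s)={}&X_i(t_0)+sV_i(t_0)\\
&-\frac1N\sum_{j\in A_n}\int_0^s(s-r)\,\nabla W\bigl(X_i(t_0+r)-X_j(t_0+r)\bigr)\,dr .
\end{align*}
If $c$ is small, the right hand side defines a contraction, in the maximum norm, on the set of tuples of holomorphic functions on $\{|s|<s_0\}$ with $|X_i(t_0+s)-X_i(t_0)|\le\eps/8$. Here we use $|V_i(t_0)|\le P$, $P\ge\eps^{-2}$, and Cauchy's estimate for the derivative of $\nabla W$. Consequently, for every $y\in\R^3$ the function $(s,x)\mapsto F_{t_0+s}(x)$, taken for $s\ge0$ and $t_0+s<n+1$, extends holomorphically to the polydisc
\[
|s|<s_0,\qquad|x^m-y^m|<\eps/8,\quad m=1,2,3,
\]
and is bounded there by $2\eps^{-2}$.

In the variables $s/s_0$ and $8(x-y)/\eps$ its Taylor coefficients are real and bounded by $2\eps^{-2}$. We keep the monomials of degree less than $L$ in each of the four variables and round their coefficients to $4^{-L}\Z^3$. On the polydisc with all radii divided by four, the resulting polynomial differs from the field by at most $C\eps^{-2}4^{-L}$. This is at most $e^{-L}$, since $\eps^{-2}\le N^{1/18}\le e^{L/18}$ and $N$ is large. The number of polynomials which can occur is at most
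\[
(C\eps^{-2}4^L)^{3L^4}\le\exp(CL^5).
\]

Divide $[0,1[$ into at most $CP/\eps$ equal intervals of length at most $s_0/4$. Let $\chi_y$, $y\in\frac\eps{32}\Z^3$, be a smooth, nonnegative partition of unity with $\chi_y$ supported in $\{\max_m|x^m-y^m|\le\eps/32\}$. An element of $\W$ is specified as follows. First choose a collection of unit cubes of the size and location allowed in Lemma~\ref{apriori}(b). Then choose one of the above polynomials $p_{j,y}$ for each time interval $j$ and each lattice point $y$ within distance $2$ of these cubes. On the $j$-th interval let $\Phi:=\sum_y\chi_y\,p_{j,y}$.

Taking the cubes from Lemma~\ref{apriori}(b) and the rounded Taylor polynomials at the left end points of the intervals, we obtain (\ref{approx}). Each cube can be chosen in at most $N^C$ ways. The number of pairs $(j,y)$ is at most
\[
C\,\Theta_1^{1/2}\eps^{-3}\cdot\Theta_1^{9/2}\eps^{-7}\cdot\eps^{-3}=C\,\Theta_1^5\,\eps^{-13},
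\]
and the bound on $\#\W$ follows.
\prfe

From now on $L:=\lceil C_2(\Lambda+\Theta_2\eps^{-3})\rceil$ with a large constant $C_2$. A {\em word} is an element $w=(w_0,\dots,w_{T-1})$ of $\W^T$. By Lemma~\ref{code} and (\ref{param}),
\begin{equation}\label{words}
\log\#\W^T\le C\,T\,\Theta_1^5\,\Theta_2^5\,\eps^{-28}\Lambda^5\le Ch^8N .
\end{equation}
Suppose we are given vectors $\zeta_i(n)\in[-1,1]^6$. For a word $w$ and $i=1,\dots,N$ we define the test orbit $Y_i^w(t)\in\R^6$, $0\le t\le T$, as follows. It starts at $Z_i(0)$, solves
\begin{equation}\label{test}
\dot x=v,\qquad\dot v=w_n(t-n,x)
\end{equation}
on $[n,n+1[$, and jumps by $\sigma\zeta_i(n+1)$ at time $n+1$. Test orbits do not interact and are never deleted.

\begin{lemma}\label{shadow}
There are random variables $\zeta_i(n)$ such that the family $(Z_i(0),\zeta_i(n))_{i,n}$ has the same law as $(Z_i(0),\xi_i(n))_{i,n}$, and such that with probability at least $1-1/N$ some word $w$ satisfies
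\[
|Z_i(t)-Y_i^w(t)|\le1/N\qquad\text{for }n<T,\ i\in A_n,\ n\le t\le n+1 .
\]
\end{lemma}

\prf
Enumerate $\W$ and let $w_n$ be its first element which satisfies (\ref{approx}). It is determined by $A_n$ and the $Z_i(n)$, $i\in A_n$. Let $i\in A_n$, let $Y$ solve (\ref{test}), and put $D:=|Z_i-Y|$. As long as $D\le1$ we have on $[n,n+1[$
\begin{equation}\label{gronwall}
\dot D\le C\eps^{-3}D+e^{-L}.
\end{equation}

If $\sigma=0$ we take $\zeta=\xi$. Then (\ref{gronwall}) gives $|Z_i-Y_i^w|\le T\exp(C\eps^{-3}T-L)\le1/N$ for as long as the star $i$ is present, provided $C_2$ is large.

Let $\sigma>0$. For $i\in A_n$ let $Y$ be the solution of (\ref{test}) with $Y(n)=Z_i(n)$. By (\ref{gronwall}),
\[
D\le\exp(C\eps^{-3}-L)\le\sigma N^{-4}\quad\text{on }[n,n+1[ .
\]
Put $e_i(n):=Z_i(n+1-)-Y(n+1-)$, and $e_i(n):=0$ for $i\notin A_n$. We define $\zeta_i(n+1)\in[-1,1[^6$ by
\[
\zeta_i(n+1)\equiv\xi_i(n+1)+e_i(n)/\sigma\pmod{2\Z^6}.
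\]
The $e_i(n)$ depend only on the initial data and on the $\xi_j(m)$ with $m\le n$. Conditionally on these variables, the $\zeta_i(n+1)$, $i=1,\dots,N$, are therefore independent and uniformly distributed. This proves the assertion on the law.

Outside an event of probability at most $3NT\cdot N^{-4}\le1/N$, all the above congruences are equalities. Then $Z_i(n+1)=Y(n+1-)+\sigma\zeta_i(n+1)$ for $i\in A_n$. By induction, $Y_i^w(n+1)=Z_i(n+1)$ for all $n<T$ and $i\in A_n$. Between integer times the distance is at most $\sigma N^{-4}$.
\prfe

The errors thus serve only to limit the number of digits of the field which matter. We can now prove the Casimir inequalities.

\begin{theorem}\label{casimir}
Under the assumptions on the parameters the following holds with probability at least $1-2/N$. For every state $\mu$ there is a compactly supported density $g\in\K(\fin)$ which is obtained from $\mu$ by discarding mass at most $h^2$ and moving the remaining mass by at most $3h^3$. In particular,
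\begin{equation}\label{close}
d(\mu,g)\le2h^2,\qquad\int g\le|\mu|,\qquad\cH(g)\le\cH_\eps(\mu)+Ch .
\end{equation}
Moreover $d(\mu_0,\fin)\le4h^2$.
\end{theorem}

\prf
For a fixed word $w$ and a fixed time $t$ the points $Y_1^w(t),\dots,Y_N^w(t)$ are independent and identically distributed. Their density $f_t^w$ arises from $\fin$ by volume preserving flows and convolutions, so $f_t^w\in\K(\fin)$. Let $\nu_t^w$ be their empirical measure.

We partition $\R^6$ into cubic cells of side $h^3$ and put $M:=C_3\Theta_1^6h^{-31}$ with a large constant $C_3$. Let ${\cal S}$ be the family of all unions of at most $M$ cells contained in $\{|z|\le3N^2\}$. Since $\Theta_1^6\le T^\kappa$,
\[
\log\#{\cal S}\le CM\log N\le Ch^5N .
\]
For fixed $w$, $t$, and $S\in{\cal S}$, Hoeffding's inequality shows that
\begin{equation}\label{lln}
\nu_t^w(S)\le f_t^w(S)+h^2
\end{equation}
fails with probability at most $\exp(-2h^4N)$. We sum over all words, all $S\in{\cal S}$, and all $t\in N^{-2}\Z\cap[0,T]$. By (\ref{words}), the probability that (\ref{lln}) fails for one of them is at most
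\[
\exp(Ch^5N-2h^4N)\le\exp(-h^4N)\le1/N .
\]
We exclude this event and the exceptional event of Lemma~\ref{shadow}, and let $w$ be the word from that lemma.

Let $\mu=\mu_{t,A}$ be a state and let $t'$ be the largest element of $N^{-2}\Z$ with $t'\le t$. No jump occurs in $]t',t]$, so
\[
|Z_i(t)-Y_i^w(t')|\le C/N\le h^3/2,\qquad i\in A .
\]
Write $f:=f_{t'}^w$ and $\nu_A:=\frac1N\sum_{i\in A}\delta_{Y_i^w(t')}\le\nu_{t'}^w$. On each cell $\omega$ we define
\[
g:=\frac{\min\{\nu_A(\omega),f(\omega)\}}{|\omega|}.
\]
Then $g$ is at most the cell average of $f$, and hence $g\in\K(\fin)$.

Let $S$ be the union of the cells with $\nu_A(\omega)>f(\omega)$. Each of them contains a point $Y_i^w(t')$ with $i\in A$. By Lemma~\ref{apriori}(b) their number is at most $C\Theta_1^{9/2}\eps^{-7}P^3h^{-18}\le M$, so $S\in{\cal S}$. By (\ref{lln}),
\[
|\mu|-\int g=\nu_A(S)-f(S)\le h^2 .
\]
To pass from $\mu$ to $g$, we keep the fraction $\min\{1,f(\omega)/\nu_A(\omega)\}$ of each star $i\in A$ with $Y_i^w(t')\in\omega$ and spread it uniformly over $\omega$. This moves mass by at most $(\sqrt6+1/2)h^3\le3h^3$.

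The first two assertions in (\ref{close}) are now clear. Discarding mass $h^2$ does not raise the kinetic energy, and it raises the softened potential energy by at most $h^2/\eps\le h$. By Lemma~\ref{apriori}(a), moving the rest changes $\cH_\eps$ by at most $Ch^3(\eps^{-1/2}+\eps^{-2})\le Ch$. Since $\cH(g)\le\cH_\eps(g)$, the third assertion follows.

Finally, for $t=0$ we have $f=\fin$ and $\int g\ge1-h^2$, and $g$ lies below the cell average of $\fin$. Hence $d(g,\fin)\le h^2+3h^3\le2h^2$.
\prfe

\section{Minimizers of the energy}

From now on $\fin=f_0$, where $f_0$ satisfies the following

\smallskip\noindent
{\bf Assumptions on $f_0$:} $f_0$ is a compactly supported probability density of the form (\ref{steady}). The function $\phi$ is continuous, and there is $E_0<0$ such that
\begin{itemize}
\item[($\phi$1)] $\phi=0$ on $[E_0,\infty[$;
\item[($\phi$2)] $\phi$ is $C^1$ with $\phi'<0$ on $]-\infty,E_0[$.
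\end{itemize}
These assumptions hold for the polytropes $\phi(E)=c(E_0-E)_+^k$ with $0<k<7/2$ and for the King models $\phi(E)=c(e^{b(E_0-E)}-1)_+$. We fix $E_*\in\,]E_0,0[$ and write $U_0:=U_{f_0}$. A superscript $a\in\R^3$ denotes translation by $a$ in $x$, and
\[
\dist(\mu):=\inf_ad(\mu,f_0^a).
\]

Let $u(b):=\sup\{\int_Sf_0\mid|S|\le b\}$. For $g\in\K(f_0)$, $\lambda\ge0$, and every set $S$ of finite measure,
\begin{equation}\label{chain}
\int_S(g-\lambda)\le\int(g-\lambda)_+\le\int(f_0-\lambda)_+ .
\end{equation}
Optimizing in $\lambda$ we find that $\int_Sg\le u(|S|)$. For a potential $U$ we define
\begin{gather*}
S_U(s):=\Bigl\{(x,v)\ \Big|\ \frac12|v|^2+U(x)<s\Bigr\},\\
J(U):=\frac1{8\pi}\|\nabla U\|_2^2-\int_{-\infty}^0u\bigl(|S_U(s)|\bigr)\,ds .
\end{gather*}
By the layer cake formula, the last term including its sign equals $\int(\frac12|v|^2+U)f^{*U}$. Here $f^{*U}$ is the rearrangement of $f_0$ which is a nonincreasing function of $\frac12|v|^2+U$. Thus $J$ is the reduced functional of \cite{LMR}, up to the normalization of the Poisson equation, and $J(U_0)=\cH(f_0)$. We use the following result.

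\smallskip\noindent
{\bf Local coercivity} \cite[Proposition 3.1]{LMR}. {\em There are $c_0,\delta_0>0$ with the following property. Let $U\le0$ be continuous and vanish at infinity, with $\nabla U\in L^2$ and $\inf_x(1+|x|)|U(x)|>0$. If
\[
\inf_a\bigl(\|U-U_0^a\|_\infty+\|\nabla U-\nabla U_0^a\|_2\bigr)<\delta_0,
\]
then $J(U)-J(U_0)\ge c_0\inf_a\|\nabla U-\nabla U_0^a\|_2^2$.}

\smallskip
Deleting stars may raise the energy by $|E_*|$ per unit mass. The next lemma shows that loss of mass raises the minimal energy by more than that. It plays the role of the scaling inequality in \cite[Lemma 4]{GR}.

\begin{lemma}\label{lower}
There are $\eta_0,c>0$ such that every $g\in\K(f_0)$ with $\dist(g)\le\eta_0$, $\ekin(g)<\infty$, and $\cH(g)\le\cH(f_0)+|E_*|+1$ satisfies
\[
\cH(g)-\cH(f_0)\ge(|E_*|+c)\Bigl(1-\int g\Bigr)+c\inf_a\|\nabla U_g-\nabla U_0^a\|_2^2 .
\]
\end{lemma}

\prf
By (\ref{interp}), $\ekin(g)$ and $\|\rho_g\|_{5/3}$ are bounded by a constant. Choose $a$ with $d(g,f_0^a)\le2\eta_0$. For $0<r\le1$ we split $1/|x|$ into $\min\{1/|x|,1/r\}$ and a remainder whose norm in $L^{5/2}$ is at most $Cr^{1/5}$. This gives
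\[
\beta:=\|U_g-U_0^a\|_\infty\le C(r^{-2}\eta_0+r^{1/5}).
\]
Moreover,
\[
\|\nabla U_g-\nabla U_0^a\|_2^2=-4\pi\int(U_g-U_0^a)(\rho_g-\rho_{f_0}^a)\le8\pi\beta .
\]
We choose first $r$ and then $\eta_0$ so small that $g\neq0$, that $\beta\le(E_*-E_0)/2$, and that $\beta+\sqrt{8\pi\beta}<\delta_0$. Since $0\ne\rho_g\in L^1\cap L^{5/3}$, the local coercivity applies to $U:=U_g$.

Next,
\[
\cH(g)=\frac1{8\pi}\|\nabla U\|_2^2+\int\Bigl(\frac12|v|^2+U\Bigr)g
\ge\frac1{8\pi}\|\nabla U\|_2^2-\int_{-\infty}^0\int_{S_U(s)}g\ ds .
\]
The inner integral is at most $u(|S_U(s)|)$ for all $s<0$. For $E_0+\beta\le s<0$ the set $S_U(s)$ contains $\{f_0^a>0\}$, so $u(|S_U(s)|)=1$, whereas the inner integral is at most $\int g$. Hence
\[
\cH(g)\ge J(U)+(|E_0|-\beta)\Bigl(1-\int g\Bigr).
\]
Since $|E_0|-\beta\ge|E_*|+(E_*-E_0)/2$, the assertion follows.
\prfe

\begin{theorem}\label{compact}
For every $\eta>0$ there is $\delta>0$ such that every $g\in\K(f_0)$ with $\dist(g)\le\eta_0$, $\ekin(g)<\infty$, and
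\[
\cH(g)\le\cH(f_0)+|E_*|\Bigl(1-\int g\Bigr)+\delta
\]
satisfies $\dist(g)\le\eta$.
\end{theorem}

\prf
Let $g_n$ satisfy the hypotheses with $\delta_n\to0$. We must show that $\dist(g_n)\to0$ along a subsequence. By Lemma~\ref{lower}, $\int g_n\to1$, and after translations $\nabla U_{g_n}\to\nabla U_0$ in $L^2$. Therefore $\limsup\ekin(g_n)\le\ekin(f_0)$.

A subsequence converges weak-$*$ in $L^\infty$ to some $g\in\K(f_0)$ with $\ekin(g)\le\ekin(f_0)$. Since the kinetic energies are bounded, $\rho_{g_n}\to\rho_g$ in the sense of distributions, and hence $\rho_g=\rho_{f_0}$. With $E$ as in (\ref{steady}) we conclude that
\[
-\int_{-\infty}^0\int_{\{E<s\}}g\ ds\le\int Eg\le\int Ef_0=-\int_{-\infty}^0\int_{\{E<s\}}f_0\ ds .
\]
On the other hand,
\[
\int_{\{E<s\}}g\le u(|\{E<s\}|)=\int_{\{E<s\}}f_0,\qquad s<0,
\]
so equality holds here for almost all $s$.

For such an $s<E_0$ take $S=\{E<s\}$ and $\lambda=\phi(s)$ in (\ref{chain}). The two outer terms are then equal. This forces $g\ge\phi(s)$ a.e.\ on $\{E<s\}$ and $g\le\phi(s)$ a.e.\ on $\{E\ge s\}$. Using a countable dense set of such values $s$ and the continuity of $\phi$, we obtain $g=f_0$. No mass is lost in the limit, so $g_n\to f_0$ narrowly and $d(g_n,f_0)\to0$.
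\prfe

\section{Dynamical stability}

We recall that $\kappa=11$ for the Hamiltonian system, $\kappa=1$ if $\sigma>0$ and escapers are deleted, and $\kappa=6$ in the two remaining cases. Also, $\Lambda=\log N$ if $\sigma=0$ and $\Lambda=\log(1/\sigma)$ otherwise.

\begin{theorem}\label{main}
Let $f_0$ satisfy the assumptions of Section 4, let $E_0<E_*<0$, and let the stars be sampled independently from $f_0$. For every $\eta>0$ there is $\eps_0>0$ such that the following holds. If $0<\eps\le\eps_0$, $N\ge3$, $0\le\sigma\le N^{-3}$, and the integer $T\ge1$ satisfies
\[
T^\kappa\Lambda^5\le\eps^{36}N,
\]
then with probability at least $1-3/N$,
\[
\inf_{a\in\R^3}d(\mu_t,f_0^a)\le\eta\qquad\text{for all }0\le t\le T .
\]
In particular, at most $\eta N$ stars are deleted up to time $T$.
\end{theorem}

\prf
We may assume that $3\eta\le\eta_0$. For $\eps_0\le h_0$ the assumptions on the parameters hold with $h=\eps$.

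We first estimate the initial energy. Since $W\ge-1/\eps=W(0)$, the expectation of $\cH_\eps(\mu_0)$ is at most $\cH_\eps(f_0)$. Since $\rho_{f_0}$ is bounded and $0\le W(x)+1/|x|\le\eps/|x|^2$, we have $\cH_\eps(f_0)\le\cH(f_0)+C\eps$. Changing one of the $Z_i(0)$ within the support of $f_0$ changes $\cH_\eps(\mu_0)$ by at most $C/(N\eps)$. By McDiarmid's bounded differences inequality,
\[
\cH_\eps(\mu_0)\le\cH(f_0)+C\eps
\]
outside an event of probability $\exp(-c\eps^4N)\le1/N$. We exclude this event and the exceptional event of Theorem~\ref{casimir}.

Let $\mu$ be any state and let $g\in\K(f_0)$ be the density from Theorem~\ref{casimir}. By Lemma~\ref{apriori}(a) and (\ref{close}),
\begin{equation}\label{final}
d(\mu,g)\le2\eps^2,\qquad\cH(g)\le\cH(f_0)+|E_*|\Bigl(1-\int g\Bigr)+C\eps .
\end{equation}

Now run through the states in the order of time, deleting the stars one by one at integer times. The quantity $\dist(\mu)$ starts at a value of at most $4\eps^2$. It is continuous between integer times. It jumps by at most $\sqrt6\,\sigma$ in step (R) and by at most $1/N$ at each single deletion. Suppose that it exceeds $\eta$ at some point. For $\eps_0$ small there is then a state with $\eta<\dist(\mu)\le2\eta$, and the corresponding density satisfies
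\[
\eta/2<\dist(g)\le3\eta\le\eta_0 .
\]
Let $\delta$ be the number which Theorem~\ref{compact} provides for $\eta/2$. If $C\eps_0\le\delta$, that theorem and (\ref{final}) give $\dist(g)\le\eta/2$, a contradiction. The last assertion follows by using the test function $\psi=-1$ in the definition of $d$.
\prfe

\bigskip\noindent
{\bf Final Remarks:}
\begin{itemize}
\item[(a)]
Theorem~\ref{casimir} does not require stability. For any $\fin$, (\ref{interp}) and (\ref{close}) bound $\|\rho_g\|_{5/3}$ independently of $\eps$. Hence up to time $T$ no ball of radius $r$ contains more than a fraction $C(r+h^3)^{6/5}+h^2$ of the stars. However violent the collisionless dynamics may be, no macroscopic part of the system undergoes core collapse during this time.

\item[(b)]
For polytropes with $0<k<3/2$ and small $|E_*|$, the original method replaces the result quoted from \cite{LMR}. Here $f_0$ minimizes ${\cal D}(g)=\cH(g)+c\int g^{1+1/k}$ at mass one, for a suitable $c>0$, and it is the only minimizer up to translations \cite{R}. The infima at mass $m\le1$ obey the scaling inequality ${\cal D}_m\ge m^{1+\alpha}{\cal D}_1$ with $\alpha>0$ and ${\cal D}_1<0$, cf.\ \cite{GR}. A density $g$ of mass $m$ as in Theorem~\ref{compact} thus satisfies
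\[
{\cal D}_1+|{\cal D}_1|(1-m)\le{\cal D}(g)\le{\cal D}_1+|E_*|(1-m)+\delta .
\]
If $|E_*|<|{\cal D}_1|$ and $\delta\to0$, then $m\to1$, and the densities $g/m$ form a minimizing sequence. Such sequences are compact up to translations \cite{R}.

\item[(c)]
Several questions remain open. We need an analytic softening and do not treat $\eps=0$; no attempt was made to optimize the exponent $36$. The time $N/(\log N)^5$ is reached only with both the errors and the deletion. Without errors the field must be known to about $T$ digits, and without deletion it must be known in a growing region. Each of these costs a factor $T^5$, so for the Hamiltonian system the range between $N^{1/11}$ and $N$ is not covered. Finally, our results are lower bounds. That the galaxy does change on times of order $N$ is expected, but is not proved here.
\end{itemize}

\end{document}
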